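\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\title{Vertex Angles of Simplices\\and the Simplex Bound for Sphere Coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(d\ge2\), let \(\alpha_0,\ldots,\alpha_d\) be the solid angles at the
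vertices of a simplex in \(\R^d\), and let \(\alpha_*\) be the vertex angle of
the regular simplex. We prove
\[
 \alpha_0\alpha_1\cdots\alpha_d\ \le\ \alpha_*^{\,d+1},
\]
with equality only for the regular simplex. In particular, the regular simplex
uniquely maximizes the smallest vertex angle in every dimension, which answers
a question of Karasev, Kyn\v cl, Pat\'ak, Pat\'akov\'a, and Tancer. The proof
shares a feature with one by Mulgund: bounds that fail one row at a time can hold in
aggregate at a minimizer.

Vertex angles also underlie the 1959 bound of Coxeter, Few, and Rogers, by
which every covering of \(\R^d\) by unit balls has density at least
\((1-o(1))\,d/(e\sqrt e)\). We prove that this bound is not asymptotically
sharp: for some absolute constant \(c>0\) and all large \(d\), the density is
at least \((1+c)\,d/(e\sqrt e)\).
\end{abstract}

\section{Introduction}\label{sec:intro}

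In 2015 Karasev, Kyn\v cl, Pat\'ak, Pat\'akov\'a, and Tancer asked how large
the smallest solid angle of a \(d\)-dimensional simplex can be, and whether the
regular simplex is extremal \cite{KKPPT}. The question arose from their
estimate of the constant in Pach's selection theorem. In the plane it says
that every triangle has an angle of at most \(60^\circ\). Akopyan and Karasev
answered it for tetrahedra and obtained results in dimension four \cite{AK}.
We answer it in every dimension, in a stronger product form.

The question concerns Gaussian orthant probabilities. Write \(\gamma_m\) for
standard Gaussian measure on \(\R^m\). If a simplex in \(\R^d\) has vertices
\(p_0,\ldots,p_d\), its \emph{angle} at \(p_i\) is
\[
 \alpha_i=\gamma_d(C_i),\qquad
 C_i=\Bigl\{\sum_{j\ne i}t_j(p_j-p_i):t_j\ge0\Bigr\}.
\]
This is the fraction of the unit sphere that lies in the cone \(C_i\).

The same angles enter a classical covering problem. Let \(\theta_d\) be the
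least density of a covering of \(\R^d\) by unit balls. The centers of a
covering span a Delaunay tessellation, and the angles of its simplices at each
center sum to one. From this Coxeter, Few, and Rogers \cite{CFR} derived the
\emph{simplex bound}
\begin{equation}\label{eq:cfr}
 \theta_d\ge\tau_d,\qquad \tau_d=(1+o(1))\,\frac{d}{e\sqrt e}.
\end{equation}
Here \(\tau_d\) is the density that a tiling by regular simplices of
circumradius one would give, if such a tiling existed.

\subsection{The main results}

Let \(\alpha_*\) be the angle at a vertex of the regular simplex in \(\R^d\).

\begin{theorem}\label{thm:angles}
For every \(d\ge2\) and every simplex in \(\R^d\),
\begin{equation}\label{eq:main}
 \prod_{i=0}^d\alpha_i\le\alpha_*^{\,d+1},
\end{equation}
with equality if and only if the simplex is regular. Consequently every
nonregular simplex has a vertex with \(\alpha_i<\alpha_*\).
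\end{theorem}

For \(d\ge3\) the geometric mean cannot be replaced by the arithmetic mean. As
one vertex approaches the interior of the opposite facet, its angle tends to
\(1/2\), which exceeds \((d+1)\alpha_*\).

\begin{theorem}\label{thm:covering}
There is an absolute constant \(c>0\) such that
\[
 \theta_d\ge(1+c)\,\tau_d
\]
for all sufficiently large \(d\).
\end{theorem}

Theorem~\ref{thm:covering} decides whether \eqref{eq:cfr} is asymptotically
sharp. It does not determine the order of growth of \(\theta_d\), and our
proof, which is by contradiction, gives no numerical value of \(c\).

\subsection{Relation to earlier work}

The general bound on the smallest angle in \cite{KKPPT} has the form
\((C\log d/d)^{d/2}\). It comes from comparing a vertex cone with a circular
cone, by the spherical inequality of Gao, Hug, and Schneider \cite{GHS}. Since
\(\alpha_*^{1/d}\sim\sqrt{e/(2\pi d)}\), Theorem~\ref{thm:angles} improves that
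bound by a superexponential factor. Solid angles are also used to measure the
shape of simplices; see \cite{Licht} for recent comparisons with other
measures.

Mulgund \cite{Mulgund} proved that the regular simplex has the least Gaussian
measure among simplices containing a centered ball, and the spherical form of
this statement has since been established \cite{Caps}. These are lower bounds
at fixed inradius. We need upper bounds, so we use a lemma from
\cite{Mulgund} but neither theorem.

For coverings, Rogers proved \(\theta_d\le(1+o(1))\,d\log d\) \cite{Rogers57},
and Dumer gained a factor of two \cite{Dumer}. The simplex bound for packings
was superseded in high dimensions by Kabatiansky and Levenshtein \cite{KL}. To
our knowledge, the leading constant in \eqref{eq:cfr} has not previously been
improved. Recent work on lattice coverings by general convex bodies \cite{LL}
and on partial coverings of density one \cite{HK} concerns different questions.

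\subsection{The difficulty and the idea}

Beyond the plane, the vertex angles have no fixed sum, and a single angle can
be far larger than \(\alpha_*\). Thus \eqref{eq:main} cannot be proved one
vertex at a time.

Mulgund meets a similar obstacle in \cite{Mulgund}. There a derivative of a
Gaussian probability splits into one term for each row of a Gram matrix, and
the required bound may fail for individual rows. At a minimizer, however, the
first-order conditions form a matrix with nonnegative off-diagonal entries.
Together with log-concavity, this matrix controls all the rows at once. Our
proof resembles that one, with a different minimization and a different way of
combining rows. Three ingredients prove \eqref{eq:main}.

\emph{Sections.} Cut \(C_i\) by a hyperplane at distance one from its apex.
Symmetrization bounds \(\alpha_i\) by an increasing function \(\Psi\) of the
volume of the section, and \(\log\Psi\) is concave in the logarithm of that
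volume. So it suffices to bound a product of \(d+1\) volumes.

\emph{First-order conditions.} At each vertex, choose the hyperplane that
minimizes the volume of the section. If \(u_i\) is its unit normal, then
\[
 \sum_{j\ne i}w_{ij}(p_j-p_i)=d\,u_i,\qquad
 w_{ij}=\frac1{\ip{u_i}{p_j-p_i}}>0.
\]
These equations are the rows of a weighted Laplacian, and the volume of the
\(i\)-th section is proportional to the product of the weights in row \(i\).

\emph{Aggregation.} The matrix-tree theorem bounds the minors of the Laplacian
from below in terms of the product of all its weights. The same minors are
bounded from above because the \(u_i\) are unit vectors.

For Theorem~\ref{thm:covering} we again examine a minimizer row by row. In a
covering that nearly attains \eqref{eq:cfr}, a typical row of the Gram matrix
of a typical Delaunay simplex must be close to a row for the regular simplex.
We then test that row by moving a random point away from the corresponding
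vertex. Adding independent Gaussian noise shows that the moved point is still
typical, whereas the regular row forces it to see too many nearby centers.

\subsection{Organization}

Section~\ref{sec:reduction} reduces Theorem~\ref{thm:angles} to a bound for
minimizing sections. Section~\ref{sec:gaussian} proves the two Gaussian lemmas
used in the reduction. Section~\ref{sec:aggregate} proves the aggregate bound
and gives a consequence for polar cones. Section~\ref{sec:covering} proves
Theorem~\ref{thm:covering}, and Section~\ref{sec:open} states two open
problems.

\section{Reduction to a bound at minimizing sections}\label{sec:reduction}

Let \(C\subset\R^d\) be the cone generated by linearly independent vectors
\(e_1,\ldots,e_d\). A unit vector \(u\) is \emph{admissible} if
\(\ip{u}{e_j}>0\) for every \(j\). In that case
\[
 K_u=\{x\in u^\perp:u+x\in C\}
\]
is a \((d-1)\)-simplex with vertices \(e_j/\ip{u}{e_j}-u\), which we call a
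\emph{section} of \(C\). Computing the volume of
\(C\cap\{\ip{u}{x}\le1\}\) in two ways gives
\begin{equation}\label{eq:section-volume}
 \vol_{d-1}(K_u)=\frac{|\det(e_1,\ldots,e_d)|}{(d-1)!\,\prod_j\ip{u}{e_j}}.
\end{equation}
The cone is \emph{regular} if some \(K_u\) is a regular simplex centered at the
origin. Let \(\Psi(A)\) be the Gaussian measure of a regular cone for which
this section has volume \(A\).

\begin{lemma}\label{lem:comparison}
For every admissible \(u\) we have \(\gamma_d(C)\le\Psi(\vol_{d-1}K_u)\).
Equality holds if and only if \(K_u\) is regular and centered at the origin.
\end{lemma}

\begin{lemma}\label{lem:concavity}
The function \(s\mapsto\log\Psi(e^s)\) is concave and strictly increasing on
\(\R\).
\end{lemma}

A regular \(d\)-simplex of height one has edge length \(\sqrt{2d/(d+1)}\), so
its facets have volume
\begin{equation}\label{eq:Astar}
 A_*=\frac{d^{d/2}}{(d-1)!\,(d+1)^{(d-1)/2}},\qquad\text{and}\qquad
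 \alpha_*=\Psi(A_*).
\end{equation}
The next proposition is all that we need to know about the simplex as a whole.

\begin{proposition}\label{prop:aggregate}
Let \(p_0,\ldots,p_d\) be the vertices of a simplex in \(\R^d\). Each vertex
cone \(C_i\) has an admissible vector \(u_i\) minimizing the volume of the
section. If \(A_i\) is this least volume, then
\begin{equation}\label{eq:aggregate}
 \prod_{i=0}^dA_i\le A_*^{\,d+1}.
\end{equation}
If equality holds, then for each \(i\) the number \(\ip{u_i}{p_j-p_i}\) is the
same for all \(j\ne i\).
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:angles} from
Proposition~\ref{prop:aggregate}]
Lemma~\ref{lem:comparison}, Lemma~\ref{lem:concavity}, and
\eqref{eq:aggregate} give
\[
 \prod_i\alpha_i\le\prod_i\Psi(A_i)
 \le\Psi\Bigl(\prod_iA_i^{1/(d+1)}\Bigr)^{d+1}
 \le\Psi(A_*)^{d+1}=\alpha_*^{\,d+1}.
\]
Suppose that equality holds. By Lemma~\ref{lem:comparison}, every minimizing
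section is regular and centered. Hence, for fixed \(i\), the vectors
\((p_j-p_i)/\ip{u_i}{p_j-p_i}\) have equal lengths. Since \(\Psi\) is strictly
increasing, equality also holds in \eqref{eq:aggregate}, so their denominators
are equal. Thus any two edges with a common vertex have the same length, and
the simplex is regular. The converse is clear.
\end{proof}

\section{The Gaussian measure of a section}\label{sec:gaussian}

Let \(\varphi\) be the standard Gaussian density on \(\R\). Conditioning on the
coordinate along \(u\) gives
\begin{equation}\label{eq:slice}
 \gamma_d(C)=\int_0^\infty\varphi(t)\,\gamma_{d-1}(tK_u)\,dt.
\end{equation}

\subsection{Symmetrization}

Steiner symmetrization along an edge is a classical tool for simplices.
B\"or\"oczky used it in spherical space \cite{Boroczky}.

\begin{proof}[Proof of Lemma~\ref{lem:comparison}]
By \eqref{eq:slice}, it suffices to prove the following claim. Among simplices
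of a given volume \(v\) in \(\R^m\), \(m\ge1\), the maximizers of
\(\gamma_m\) are exactly the regular simplices centered at the origin.

We first show that a maximizer exists. Along a maximizing sequence the measure
is bounded below, so each simplex meets a fixed ball in a set whose volume is
bounded below. Each simplex therefore contains a ball of fixed radius whose
center lies in a fixed bounded set. The convex hull of that ball and any vertex
has volume at most \(v\), so the vertices are bounded. A subsequence converges
to a simplex of volume \(v\), and this simplex is a maximizer.

Let \(K\) be a maximizer, let \([p,q]\) be an edge, and put
\(H=(p-q)^\perp\). The orthogonal projection of \(K\) to \(H\) is a simplex
\(K'\). Its vertices are the common image \(p'\) of \(p\) and \(q\), and the
images of the other vertices. The chord of \(K\) over \(x\in K'\) has length
\(\beta(x)|p-q|\), where \(\beta\) is the barycentric coordinate of \(p'\) in
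\(K'\). Sliding each chord until its midpoint lies in \(H\) thus produces
another simplex of volume \(v\). Its vertices are \(p'\pm(p-q)/2\) and the
other vertices of \(K'\).

Centering an interval strictly increases its Gaussian measure unless it is
already centered. Since \(K\) is a maximizer, it equals the new simplex. Thus
\(H\) is the perpendicular bisector of \([p,q]\) and contains all other
vertices. This holds for every edge, so \(K\) is regular with circumcenter
\(0\). All such simplices of volume \(v\) have the same measure.
\end{proof}

\subsection{Concavity under dilation}

For \(m\ge2\) and \(t>0\), let \(D_m(t)\) be the Gaussian measure of the
centered regular simplex of inradius \(t\) in \(\R^{m-1}\). Then
\(D_m(0+)=0\), and
\begin{equation}\label{eq:recurrence}
 D_2'(t)=2\varphi(t),\qquad
 D_m'(t)=m\,\varphi(t)\,D_{m-1}\Bigl(t\sqrt{\tfrac m{m-2}}\Bigr)\quad(m\ge3).
\end{equation}
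This is the recurrence of McKay and Nair \cite{McKay,Nair}; a proof in this
normalization is in \cite[Lemma~2.3]{Mulgund}. It shows that \(D_m(e^s)\) is
log-concave in \(s\). That fact is a case of the B-inequality, for which see
\cite{CFM} and, for bodies with reflection symmetries, \cite{BC}.

\begin{proof}[Proof of Lemma~\ref{lem:concavity}]
We use Pr\'ekopa's theorem that marginals of log-concave functions are
log-concave \cite{Prekopa}. The function \(e^s\varphi(e^s)\) is log-concave. By
\eqref{eq:recurrence} and induction on \(m\), so is the derivative of
\(s\mapsto D_m(e^s)\), and hence so is its integral over \((-\infty,s]\).

By \eqref{eq:slice}, the regular cone whose section has inradius \(e^s\) has
measure
\[
 \int_\R e^v\varphi(e^v)\,D_d(e^{s+v})\,dv.
\]
This is strictly increasing in \(s\), and it is log-concave by Pr\'ekopa's
theorem. Finally, the logarithm of the volume of the section is \((d-1)s\) plus
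a constant.
\end{proof}

\section{First-order conditions and the aggregate bound}\label{sec:aggregate}

\subsection{The minimizing section}

By \eqref{eq:section-volume}, minimizing the volume of \(K_u\) amounts to
maximizing \(\prod_j\ip{u}{e_j}\) over unit vectors \(u\) with
\(\ip{u}{e_j}\ge0\) for all \(j\). The maximum exists and is positive, so it is
attained at an admissible \(u\). There \(\sum_je_j/\ip{u}{e_j}\) is a multiple
of \(u\). Taking the inner product with \(u\) identifies the multiple:
\begin{equation}\label{eq:first-order}
 \sum_{j=1}^d\frac{e_j}{\ip{u}{e_j}}=d\,u.
\end{equation}
In other words, the minimizing section has its centroid at the origin. Such
sections are familiar in the theory of convex cones; see \cite{Gigena}.

\subsection{From the rows to their product}

\begin{proof}[Proof of Proposition~\ref{prop:aggregate}]
Let \(V\) be the volume of the simplex, and put
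\(w_{ij}=1/\ip{u_i}{p_j-p_i}>0\) for \(j\ne i\). By
\eqref{eq:section-volume} and \eqref{eq:first-order},
\begin{equation}\label{eq:rows}
 A_i=dV\prod_{j\ne i}w_{ij},\qquad
 \sum_{j\ne i}w_{ij}(p_j-p_i)=d\,u_i.
\end{equation}
Define a matrix \(S\), which need not be symmetric, by \(S_{ij}=w_{ij}\) for
\(j\ne i\) and \(S_{ii}=-\sum_{j\ne i}w_{ij}\). Its rows sum to zero. So for
any \(k\), the second identity in \eqref{eq:rows} can be written as
\[
 \sum_{j\ne k}S_{ij}(p_j-p_k)=d\,u_i\qquad(i\ne k).
\]
Let \(\sigma_k\) be the absolute value of the minor of \(S\) obtained by
deleting row and column \(k\), and let \(\eta_k=|\det(u_i)_{i\ne k}|\). Taking
determinants gives
\begin{equation}\label{eq:determinants}
 \sigma_k\,d!\,V=d^d\,\eta_k\qquad(0\le k\le d).
\end{equation}

We bound the \(\sigma_k\) from below by the directed matrix-tree theorem
\cite{Tutte}. It states that
\[
 \sigma_k=\sum_{\mathcal T}\ \prod_{(i\to j)\in\mathcal T}w_{ij},
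\]
where \(\mathcal T\) runs over the spanning trees on \(\{0,\ldots,d\}\), with
every edge directed toward \(k\). There are \(N=(d+1)^{d-1}\) such trees for
each \(k\). Over all \(k\) they contain \((d+1)Nd\) directed edges, so by
symmetry each of the \(d(d+1)\) ordered pairs occurs \(N\) times. Applying the
arithmetic--geometric mean inequality to each \(\sigma_k\) and multiplying, we
obtain
\begin{equation}\label{eq:trees}
 \prod_k\sigma_k\ge N^{d+1}\prod_{i\ne j}w_{ij}.
\end{equation}

We bound the \(\eta_k\) from above by the Cauchy--Binet formula. The matrix
\(\sum_iu_iu_i^\top\) is positive semidefinite with trace \(d+1\), so
\[
 \sum_k\eta_k^2=\det\Bigl(\sum_iu_iu_i^\top\Bigr)\le\Bigl(\frac{d+1}d\Bigr)^d,
 \qquad\text{and hence}\qquad
 \prod_k\eta_k^{1/(d+1)}\le\sqrt{\frac N{d^d}}.
\]
Combining this with \eqref{eq:rows}, \eqref{eq:trees}, and
\eqref{eq:determinants} gives
\[
 \prod_iA_i^{1/(d+1)}
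 \le\frac{dV}N\prod_k\sigma_k^{1/(d+1)}
 =\frac{d^d}{(d-1)!\,N}\prod_k\eta_k^{1/(d+1)}
 \le\frac{d^{d/2}}{(d-1)!\,\sqrt N}=A_*.
\]

If equality holds, it holds in \eqref{eq:trees}, so all trees directed toward a
given vertex have the same weight. For distinct \(i,j,k\), compare the star
directed toward \(k\) with the tree in which the edge \(i\to k\) is replaced by
\(i\to j\). This gives \(w_{ik}=w_{ij}\).
\end{proof}

Theorem~\ref{thm:angles} is now proved.

\subsection{A consequence for polar cones}

Write \(C^\circ=\{x:\ip{x}{y}\le0\text{ for all }y\in C\}\). The minimizing
section also gives an analogue, for spherical simplices, of the inequality of
\cite{GHS}.

\begin{corollary}\label{cor:polar}
If \(C\) is a simplicial cone in \(\R^d\) and \(C_0\) is a regular cone with
\(\gamma_d(C_0)=\gamma_d(C)\), then \(\gamma_d(C^\circ)\le\gamma_d(C_0^\circ)\).
\end{corollary}

\begin{proof}
Let \(K=K_u\) be the minimizing section of \(C\). By \eqref{eq:first-order},
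\(u\) is interior to \(C\), so \(-u\) is admissible for \(C^\circ\). The
corresponding section is the polar body \(K^\circ\subset u^\perp\). All
simplices with centroid \(0\) are linear images of one another, so
\(\vol(K)\vol(K^\circ)\) depends only on \(d\).

Let \(C_1\) be a regular cone whose centered section has the same volume as
\(K\). Then the centered section of the regular cone \(C_1^\circ\) has the same
volume as \(K^\circ\). Lemma~\ref{lem:comparison} gives
\(\gamma_d(C)\le\gamma_d(C_1)\) and
\(\gamma_d(C^\circ)\le\gamma_d(C_1^\circ)\). By the first inequality, we may
rotate \(C_0\) so that \(C_0\subset C_1\). Then \(C_1^\circ\subset C_0^\circ\),
and the second inequality finishes the proof.
\end{proof}

The polars of the vertex cones of a simplex partition \(\R^d\) up to a null
set. So Corollary~\ref{cor:polar} gives a second proof that
\(\min_i\alpha_i\le\alpha_*\), along the route taken in \cite{KKPPT}.

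\section{The simplex bound for coverings}\label{sec:covering}

It suffices to consider periodic coverings. Indeed, keeping the balls that meet
a suitable large cube and repeating them periodically increases the density of
a covering by an arbitrarily small amount.

\subsection{The angle sum}

Let \((x_k)\) be the centers of a periodic covering of \(\R^d\) by unit balls,
with density \(\delta\). Let \(X\) be uniform in a fundamental domain of the
period lattice. For every \(s\ge0\),
\begin{equation}\label{eq:mean-count}
 \E\,\#\{k:|X-x_k|\le s\}=\delta s^d.
\end{equation}

Each Delaunay cell is the convex hull of the centers on the boundary of an open
ball that contains no center. That ball has radius at most one, because its own
center is covered. Triangulate the cells periodically, without new vertices. We
use the following notation.
\begin{itemize}
\item \(T\) is the simplex containing \(X\), with circumcenter \(O\) and
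circumradius \(R\le1\).
\item For each vertex \(x_k\) of \(T\), we put \(z_k=x_k-O\), and \(b_k\) is the
corresponding barycentric coordinate of \(X\).
\item \((J,K)\) is a uniformly random ordered pair of indices of distinct
vertices of \(T\).
\item \(W\) is the point where the ray from \(x_J\) through \(X\) meets the
opposite facet, and \(\rho=|W-x_J|\).
\end{itemize}
Given the translation class of \((T,J)\), the vector \((b_k)\) is uniform on
the standard simplex, and \(W\) is uniform on the facet and independent of
\(b_J\). Also
\begin{equation}\label{eq:ray}
 |X-x_J|=(1-b_J)\rho.
\end{equation}

The next lemma, with Jensen's inequality, is essentially the argument of
\cite{CFR}; see also \cite[Chapter~8]{Rogers64}.

\begin{lemma}\label{lem:angle-sum}
We have \((d+1)\,\E\rho^{-d}=\delta\) and
\(\E\rho^2\le(1+3/d)\,\E R^2\).
\end{lemma}

\begin{proof}
Fix a simplex and one of its vertices, and regard \(\rho\) as a function of the
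point \(X\). In polar coordinates about the vertex, the integral of
\(\rho^{-d}\) over the simplex equals the angle at the vertex times the volume
of the unit ball. A center belongs to a simplex only as a vertex, so the angles
at each center sum to one. Summing over a fundamental domain proves the first
assertion.

If \(W=\sum_{k\ne J}w_kx_k\) in barycentric coordinates, then
\[
 \rho^2=\sum_kw_k|x_J-x_k|^2-\frac12\sum_{k,l}w_kw_l|x_k-x_l|^2.
\]
Here \(\E w_k=1/d\), and \(\E w_kw_l=1/(d(d+1))\) for \(k\ne l\). Let \(D\) be
the mean squared edge length of \(T\). Averaging over \(W\) and \(J\), with the
simplex fixed, gives
\[
 D-\frac{d-1}{2(d+1)}D=\frac{d+3}{2(d+1)}D.
\]
Finally \(d(d+1)D=2(d+1)^2R^2-2\bigl|\sum_kz_k\bigr|^2\), so
\(D\le2(d+1)R^2/d\).
\end{proof}

Suppose now that Theorem~\ref{thm:covering} is false. Then there are periodic
coverings, in a sequence of dimensions \(d\to\infty\), with
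\begin{equation}\label{eq:hypothesis}
 \delta\le(1+o(1))\,d\,e^{-3/2}.
\end{equation}
All limits below are taken along this sequence. Define \(r\) by
\(\delta r^d=d+1\). For random variables \(U\) and \(U'\), write
\(U\doteq U'\) if \(\E|U-U'|=o(1/d)\).

\begin{lemma}\label{lem:near-equality}
We have \(r^2=1+3/d+o(1/d)\), \(R^2\doteq1\), and \(\rho^2\doteq r^2\).
\end{lemma}

\begin{proof}
Put \(L=d\log(\rho/r)\) and \(\Lambda=\frac d2(\rho^2/r^2-1)\), so that
\(\Lambda\ge L\). Lemma~\ref{lem:angle-sum} gives \(\E e^{-L}=1\), and therefore
\begin{equation}\label{eq:gap}
 0\le\E\bigl[e^{-L}-1+L\bigr]+\E[\Lambda-L]=\E\Lambda
 \le\frac d2\Bigl(\frac{(1+3/d)\,\E R^2}{r^2}-1\Bigr).
\end{equation}
Thus \(r^2\le(1+3/d)\,\E R^2\le1+3/d\). On the other hand,
\eqref{eq:hypothesis} gives \(r^2\ge1+3/d-o(1/d)\). The first two assertions
follow, and the right side of \eqref{eq:gap} tends to zero.

Both \(e^{-L}-1+L\) and \(\Lambda-L\) are nonnegative, so both expectations
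tend to zero. For each \(\varepsilon>0\), the former quantity is at least a
positive constant times \(|L|\) when \(|L|\ge\varepsilon\). Hence
\(\E|L|\to0\), and then \(\E|\Lambda|\to0\).
\end{proof}

\subsection{The rows of the Gram matrix}

Two independent uniform unit vectors in \(\R^d\) have an inner product of order
\(d^{-1/2}\). We show that \eqref{eq:hypothesis} forces smaller inner products.

\begin{lemma}\label{lem:gram}
We have \(|X-x_J|^2\doteq r^2-2b_J\) and
\[
 \sqrt d\;\E\bigl|\ip{X-x_J}{X-x_K}\bigr|\longrightarrow0.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ray},
\[
 |X-x_J|^2-(r^2-2b_J)=(1-b_J)^2(\rho^2-r^2)-2b_J(r^2-1)+r^2b_J^2.
\]
Since \(\E b_J^m=O(d^{-m})\) for fixed \(m\), Lemma~\ref{lem:near-equality}
gives the first assertion. As \(b_J\) and \(\rho\) are independent, the same
estimate holds after multiplication by \((d+1)b_J\). Averaging that version
over \(J\) gives
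\[
 \sum_kb_k|X-x_k|^2\doteq r^2-2\sum_kb_k^2\doteq1-\frac1d.
\]
In the last step we used \(\sum_kb_k^2\doteq2/d\), which follows from the mean
\(2/(d+2)\) and the variance \(O(d^{-3})\) of this sum.

Now use the identities
\[
 \sum_kb_k|X-x_k|^2=R^2-|X-O|^2,\qquad
 |X-x_J|^2=R^2-2\ip{z_J}{X-O}+|X-O|^2.
\]
Adding them and inserting the estimates above, we find
\(\ip{z_J}{X-O}\doteq b_J-1/d\). Since \(X-O=\sum_kb_kz_k\) and
\(b_J|z_J|^2=b_JR^2\doteq b_J\), this says that
\begin{equation}\label{eq:row}
 \sum_{k\ne J}c_kb_k\doteq0,\qquad c_k=\ip{z_J}{z_k}+\frac1d.
\end{equation}
The \(c_k\) measure how far row \(J\) of the Gram matrix is from the row of a
regular simplex.

Condition on the translation class of \((T,J)\), so that the \(c_k\) are fixed.
Then
\[
 \E\Bigl(\sum_{k\ne J}c_kb_k\Bigr)^2
 =\frac{\sum c_k^2+(\sum c_k)^2}{(d+1)(d+2)}\ge\frac{\sum c_k^2}{(d+2)^2}.
\]
By Borell's lemma \cite{Borell}, there is an absolute constant \(C\) such that
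\((\E f^2)^{1/2}\le C\,\E|f|\) for every linear function \(f\) and every
log-concave probability measure. Applying this conditionally and using
\eqref{eq:row}, we get \(\E(\sum_kc_k^2)^{1/2}\to0\). The Cauchy--Schwarz
inequality then gives \(\E|\ip{z_J}{z_K}|=o(d^{-1/2})\). Finally,
\[
 \ip{X-x_J}{X-x_K}=\ip{z_J}{z_K}+\tfrac12|X-x_J|^2+\tfrac12|X-x_K|^2-R^2,
\]
and the sum of the last three terms has \(L^1\) norm \(O(1/d)\).
\end{proof}

\subsection{Counting nearby centers}

For any center \(x_k\), not necessarily a vertex of \(T\), define its
\emph{level} at \(x\), and the associated normalized count, by
\[
 \lambda_k(x)=\frac d2\Bigl(\frac{|x-x_k|^2}{r^2}-1\Bigr),\qquad
 N(x,s)=\frac{\#\{k:\lambda_k(x)\le s\}}{d+1}.
\]

\begin{lemma}\label{lem:counts}
For each fixed \(s\le0\), \(N(X,s)\to e^s\) in probability. Moreover,
\(\PP\{\lambda_J(X)\le0\}\to1\), and the expected number of centers with
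\(\lambda_k(X)\le0\) that are not vertices of \(T\) is \(o(d)\).
\end{lemma}

\begin{proof}
Let \(N_T(s)\) be the part of \(N(X,s)\) that comes from vertices of \(T\).
Lemma~\ref{lem:gram} gives \(\E|\lambda_J(X)+d\,b_J|\to0\). The \(b_k\) have
the law of \(d+1\) independent standard exponential variables divided by their
sum. So the empirical distribution of the numbers \(d\,b_k\) converges in
probability to the standard exponential law. Hence \(N_T(s)\to e^s\) in
probability, and also in \(L^1\) because \(N_T(s)\le1\). Taking \(s=0\) gives
the assertion about \(J\).

By \eqref{eq:mean-count}, \(\E N(X,s)=(1+2s/d)^{d/2}\to e^s\). The nonnegative
difference \(N(X,s)-N_T(s)\) therefore tends to zero in \(L^1\), which proves
the other two assertions.
\end{proof}

\subsection{Testing a row}

We now move \(X\) away from \(x_J\) by a distance of order \(d^{-1/2}\). Let
\(e=(X-x_J)/|X-x_J|\).

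\begin{lemma}\label{lem:move}
Fix \(a>0\). Using additional independent randomness, one can define a random
number \(s_a\) such that \(s_a\to a\) in probability and the law of
\[
 X_a=X+\frac{s_a}{\sqrt d}\,e,
\]
taken modulo the period lattice, is within \(o(1)\) of the uniform law in total
variation.
\end{lemma}

\begin{proof}
Consider the product of the uniform law on the fundamental domain with counting
measure on the centers. With respect to this measure, the law of \((X,J)\) has
density \(1/(d+1)\) on the pairs \((x,j)\) for which \(x_j\) is a vertex of the
simplex containing \(x\). Let \(\QQ\) have density \(1/(d+1)\) on the pairs
with \(|x-x_j|\le r\). By \eqref{eq:mean-count}, \(\QQ\) is a probability
measure. The two laws have common mass \(\PP\{\lambda_J(X)\le0\}\), so their
total variation distance is \(o(1)\) by Lemma~\ref{lem:counts}.

Let \(\xi\) be uniform in the centered ball of radius \(r\), let \(Z\) be an
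independent standard Gaussian vector, and put \(\sigma^2=2a\,d^{-3/2}\). Let
\(Y\) be a copy of \(|\xi+\sigma Z|\) that is independent of \((X,J)\), and set
\[
 X_a=x_J+Ye,\qquad s_a=\sqrt d\,\bigl(Y-|X-x_J|\bigr).
\]
In probability, \(|\xi|^2=1+O(1/d)\), \(\sigma\ip{\xi}{Z}=O(d^{-3/4})\), and
\(\sigma^2|Z|^2=(2a+o(1))/\sqrt d\). Thus \(Y=1+(a+o(1))/\sqrt d\). Since
\(|X-x_J|=1+O(1/d)\) in probability, \(s_a\to a\).

Under \(\QQ\), given the translation class of \(x_J\), the vector \(X-x_J\) has
the law of \(\xi\). Take \(Z\) independent of \((X,J)\). Then \(X_a-x_J\) and
\(X-x_J+\sigma Z\) are both rotation invariant, and their norms have the same
law. So under \(\QQ\) the points \(X_a\) and \(X+\sigma Z\) have the same law
modulo the lattice. Under the original law, \(X+\sigma Z\) is exactly uniform
modulo the lattice. Passing to \(\QQ\) and back costs \(o(1)\) in total
variation.
\end{proof}

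\begin{proof}[Proof of Theorem~\ref{thm:covering}]
Assume \eqref{eq:hypothesis}, and apply Lemma~\ref{lem:move} with \(a=1\) and
\(a=2\). In this proof, \(o(1)\) denotes a quantity that tends to zero in
probability. Since \(N(x,s)\) is periodic in \(x\), Lemmas~\ref{lem:counts}
and~\ref{lem:move} give
\begin{equation}\label{eq:three-counts}
 N(X_1,-3)=e^{-3}+o(1),\qquad N(X_2,-9/2)=e^{-9/2}+o(1).
\end{equation}
Along the ray, the level of every center is a quadratic function:
\begin{equation}\label{eq:quadratic}
 \lambda_k\Bigl(X+\frac s{\sqrt d}e\Bigr)
 =\lambda_k(X)+\frac{s\sqrt d\,\ip{e}{X-x_k}}{r^2}+\frac{s^2}{2r^2}.
\end{equation}

First consider the centers with \(\lambda_k(X)\le0\). By
Lemma~\ref{lem:counts}, all but \(o(d)\) of them are vertices of \(T\). By
Lemma~\ref{lem:gram} and Markov's inequality, all but \(o(d)\) of these satisfy
\(\sqrt d\,|\ip{e}{X-x_k}|\le\varepsilon_d\), for some deterministic
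\(\varepsilon_d\to0\). For such centers \eqref{eq:quadratic} gives, uniformly,
\[
 \lambda_k(X_1)=\lambda_k(X)+\tfrac12+o(1).
\]
By Lemma~\ref{lem:counts}, their contribution to \(N(X_1,-3)\) is at most
\(e^{-7/2}+o(1)\). So by \eqref{eq:three-counts}, at least
\((e^{-3}-e^{-7/2}-o(1))(d+1)\) centers satisfy
\begin{equation}\label{eq:new}
 \lambda_k(X)>0\qquad\text{and}\qquad\lambda_k(X_1)\le-3.
\end{equation}

Now follow these centers to \(X_2\). Let \(g_k(s)\) be the affine function
formed by the first two terms on the right of \eqref{eq:quadratic}. Then
\eqref{eq:new} gives \(g_k(0)>0\) and \(g_k(s_1)\le-7/2+o(1)\). Since
\(q=s_2/s_1=2+o(1)\),
\[
 g_k(s_2)=q\,g_k(s_1)-(q-1)\,g_k(0)\le-7+o(1),
\]
and hence \(\lambda_k(X_2)\le-5+o(1)\), uniformly in \(k\). With probability
tending to one, every center satisfying \eqref{eq:new} is therefore counted in
\(N(X_2,-9/2)\). By \eqref{eq:three-counts}, this requires
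\[
 e^{-3}-e^{-7/2}\le e^{-9/2}.
\]
The left side exceeds \(0.019\) and the right side is less than \(0.012\), a
contradiction. Thus \(\liminf_{d\to\infty}\theta_d/d>e^{-3/2}\), which together
with the asymptotic formula in \eqref{eq:cfr} proves the theorem.
\end{proof}

\section{Open problems}\label{sec:open}

The angle at a face of a simplex is the Gaussian measure of the tangent cone at
a relative interior point of the face.

\begin{problem}\label{prob:faces}
Let \(1\le k\le d-3\). Does every \(d\)-simplex have a \(k\)-face whose angle is
at most the angle at a \(k\)-face of the regular simplex?
\end{problem}

The case \(k=0\) is Theorem~\ref{thm:angles}, and the case \(k=d-2\) is
elementary. Indeed, the unit facet normals \(v_i\) satisfy \(\sum_ia_iv_i=0\)
with every \(a_i>0\). Since \(\sum_{i\ne j}a_ia_j\le d\sum_ia_i^2\), some pair
has \(\ip{v_i}{v_j}\le-1/d\).

\begin{problem}\label{prob:superlinear}
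Does \(\theta_d/d\) tend to infinity?
\end{problem}

Our argument cannot decide this. It uses only the Delaunay simplex that
contains a typical point, and for a Poisson process the circumball of that
simplex already has volume of order \(d\) per unit intensity. A superlinear
bound would need to detect rare, unusually deep holes.

\end{document}
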